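\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\cores}{cores}

\title{\textbf{\scshape Sums of six squares in the function field of the plane over a number field}}
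\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{section}{-1}

\section{\textsc{Introduction}}

\subsection{Context and motivation}

One purpose of the arithmetic of function fields is to decide which global questions can be settled locally. For torsors under abelian varieties the obstruction is a Tate--Shafarevich group. Izquierdo \cite{Izq} studies these groups over function fields of curves over higher local fields, and his last section shows that they can be infinite for the Jacobian of a family of curves on a surface. The present article uses such families over a number field, where Brauer groups satisfy a Hasse principle. The application is to sums of squares, the classical test of a local-global principle.

Let $k$ be a number field. Pourchet \cite{Pou} proved that every sum of squares in $k(x)$ is a sum of five squares. For the function field of an arbitrary curve, Colliot-Th\'el\`ene deduced the bound seven from Kato's Hasse principle for $H^3$ (\cite{Kat} and its appendix), and Benoist \cite{Ben} lowered it to five. In two variables, Colliot-Th\'el\`ene and Jannsen \cite{CTJ} obtained the bound eight from Jannsen's Hasse principle for $H^4$ (see \cite{Jan}). A theorem of Cassels \cite{Cas} shows that $x^2+y^2+7$ is not a sum of five squares in $\Q(x,y)$.

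Whether an element of $k(x,y)$ is a sum of six squares is a question about $H^3$, one degree below the range of Jannsen's theorem. In that degree the residues are Brauer classes on curves over $k$, and their vanishing depends on the Mordell--Weil and Tate--Shafarevich groups of the Jacobians. The aim of this article is to show that six squares nevertheless suffice for every nonsingular positive form. No finiteness conjecture is used.

\subsection{Organization of the article}

The article has five sections. The main result is the following.

\begin{theorem}[Theorem \ref{main} and Example \ref{sharp}]\label{intro}
Let $k$ be a number field and let $f\in k[x_0,x_1,x_2]$ be a form of even degree. Assume that $f$ is positive definite at every real place of $k$ and that the plane curve $f=0$ is smooth.
\begin{itemize}
\item[(i)] The form $f$ is a sum of six squares in $k(x_0,x_1,x_2)$.
\item[(ii)] For $k=\Q$, and in every degree congruent to $2$ modulo $4$, the number six cannot be lowered.
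\end{itemize}
\end{theorem}

Section 1 translates the problem into Galois cohomology and proves two lemmas on zero-cycles. The first is a version of Salberger's device \cite{Sal}, in the form that Colliot-Th\'el\`ene \cite{CT} gave it on curves of any genus. The second produces a curve on which two given points remain close at finitely many places.

Section 2 constructs a smooth variety $Y$. Its points are plane curves $P=0$ together with a constant $c$ and a splitting of the quaternion algebra $(-1,cf)$ on the curve. Explicit points with $c$ totally positive are easy to write down, whereas the theorem calls for points where $-c$ is a sum of two squares. Proposition \ref{criterion} passes from the former to the latter under purely local hypotheses.

Section 3 is the local study. The main point is a connectedness statement for $Y(\R)$. Section 4 is the global study and completes the proof. Section 5 discusses optimality.

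\begin{remark}
The theorem does not cover singular forms, so it does not determine the Pythagoras number of $k(x,y)$. The parity argument of Lemma \ref{parity} uses that the curve $f=0$ is smooth and connected.
\end{remark}

\subsection{Notation}

\noindent\textbf{Conjugation.} For a $\Q$-algebra $R$ we put $R[i]=R[t]/(t^2+1)$. A bar denotes the conjugation of $R[i]/R$, applied to functions, divisors or line bundles. A nonzero element of a field $F$ is a \emph{norm} if it is of the form $a\bar a$ with $a\in F[i]$, that is, if it is a sum of two squares.

\medskip\noindent\textbf{Symbols.} We write $(a_1,\dots,a_n)\in H^n(F,\Z/2)$ for the cup product of the classes of $a_1,\dots,a_n\in F^\times$. Thus $u$ is a norm if and only if $(-1,u)=0$. We use the homotopy invariance of unramified cohomology and the reciprocity law on a proper curve \cite{Ros}.

\medskip\noindent\textbf{Places.} A place of a number field is \emph{odd} if it is finite and does not divide $2$. Let $\Sigma$ be a finite set of even cardinality of places that do not split in $k(i)$. By class field theory, there is $u\in k^\times$ such that $(-1,u)$ is ramified exactly at $\Sigma$.

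\medskip\noindent\textbf{Zero-cycles.} Let $T$ be a smooth affine geometrically connected curve over a field $F$. Let $T^c$ be its smooth completion and $\partial T=T^c\setminus T$. We denote by $h_0(T)$ the group of zero-cycles on $T$ modulo the divisors of functions equal to $1$ on $\partial T$. If $T(F)\ne\emptyset$, its subgroup of degree zero is the group of $F$-points of a semi-abelian variety, the generalized Jacobian. We write $Nh_0(T)$ for the image of $h_0(T_{F[i]})\to h_0(T)$. It contains $2h_0(T)$.

\medskip\noindent\textbf{Setting.} Throughout, $f$ is a ternary form of degree $2e>0$ defining a smooth curve $Z\subset\PP^2$, and $K=k(\PP^2)$. A form of degree $2n$ is regarded as an element of $K$ by dividing it by $x_0^{2n}$. If $k$ has no real place, then $-1$ is a sum of four squares in $k$, and every element of $K$ is a sum of five squares. \emph{We therefore assume that $k$ has a real place.}

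\section{\textsc{Preliminaries}}

\subsection{Quadratic forms}

We use two standard results \cite{EKM}. Two $3$-fold Pfister forms with the same symbol in $H^3$ are isometric. An anisotropic quadratic form stays anisotropic over an extension of odd degree (Springer). By the second, we may replace $k$ by an extension of odd degree when proving Theorem \ref{intro}(i).

\begin{lemma}\label{pfister}
If $(-1,-1,f)=(-1,-f,\lambda)$ for some $\lambda\in K^\times$, then $f$ is a sum of six squares in $K$.
\end{lemma}

\begin{proof}
We have $(-1,-f,-1)=(-1,-1,-1)+(-1,-1,f)$, so the hypothesis gives $(-1,-1,-1)=(-1,-f,-\lambda)$. Hence
\[8\langle1\rangle\cong\langle1,1\rangle\otimes\langle1,f\rangle\otimes\langle1,\lambda\rangle .\]
The right side contains $\langle1,1,f\rangle$. By Witt cancellation, $6\langle1\rangle$ represents $f$.
\end{proof}

\subsection{Moving zero-cycles on a curve}

Let $T$ be a smooth affine geometrically connected curve over $k$ and let $u\in\OO(T)^\times$. A closed point $t$ of $T$, or of $T_{k_v}$, is called \emph{good} if $u(t)$ is a norm in the residue field of $t$.

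\begin{lemma}\label{salberger}
Let $y$ be a zero-cycle on $T$. Suppose that, for each place $v$ with $i\notin k_v$, there is a sum $z_v$ of distinct good points of $T_{k_v}$ such that $y-z_v\in Nh_0(T_{k_v})$. Then there is a sum $\Theta$ of good points of $T$ such that $y-\Theta\in Nh_0(T)$.

At finitely many prescribed places $v$ with $i\notin k_v$, we may also require $\Theta_{k_v}$ to be the sum of a cycle arbitrarily close to $z_v$ and of points whose residue fields contain $i$.
\end{lemma}

\begin{proof}
Fix a closed point $Q$ of $T$ whose residue field contains $i$. Choose a finite set $S$ of places containing the archimedean, dyadic and prescribed ones. Take it large enough that the following hold over $\OO_{k,S}$:
\begin{itemize}
\item[$\bullet$] $T^c$ has a smooth proper model, in which the closure of $\partial T$ is finite \'etale;
\item[$\bullet$] this closure is disjoint from the closures of $Q$ and of the support of $y$;
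\item[$\bullet$] $u$ is a unit on its complement $\mathcal T$.
\end{itemize}
For $n$ large, the functions $\varphi\in H^0(T^c,\OO(y+nQ))$ equal to $1$ on $\partial T$ form an affine space $\mathbb E$ over $k$. By Riemann--Roch on the fibres of the model, $\mathbb E$ extends to a torsor under a vector bundle over $\OO_{k,S}$.

Let $v\in S$ with $i\notin k_v$. The class $y+nQ-z_v$ is the image of a class of large degree in $h_0(T_{k_v(i)})$. A general effective divisor $R_v$ in that class is reduced and disjoint from $\bar R_v$ and from $z_v$. So there is $\varphi_v\in\mathbb E(k_v)$ with
\[y+nQ+\dv\varphi_v=z_v+R_v+\bar R_v .\]
The right side is reduced, and the residue fields of the points of $R_v+\bar R_v$ contain $i$.

Choose $v_0\notin S$ split in $k(i)$. By strong approximation there is $\varphi\in\mathbb E(k)$ that is close to each $\varphi_v$ and integral outside $S\cup\{v_0\}$. Put $\Theta=y+nQ+\dv\varphi$. By Krasner's lemma it has the required local shape.

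Let $t$ be a point of $\Theta$, and let $w$ be a place of $k(t)$ above a place $v$ of $k$. We check that $u(t)$ is a norm at $w$. This is clear if $i\in k_v$, and in particular if $v=v_0$. For the other $v\in S$ it follows from the approximation. For the remaining $v$, the point $t$ is $w$-integral on $\mathcal T$, because $\varphi=1$ along the boundary of the model. Then $u(t)$ is a unit at an odd place, hence a norm. By Hasse's norm theorem, $t$ is good.
\end{proof}

\subsection{Curves through linked points}

\begin{definition}
Let $Y$ be a smooth variety over $k$ and let $v$ be a real or odd place. Two points of $Y(k_v)$ are \textbf{linked} in the following cases:
\begin{itemize}
\item[$\bullet$] $v$ is real and they lie in the same connected component of $Y(k_v)$;
\item[$\bullet$] $v$ is odd and they are the images of $0$ and $1$ under a rigid analytic morphism from the closed unit disc over $k_v$ to $Y$.
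\end{itemize}
\end{definition}

At an odd place, each point of $Y(k_v)$ has a neighbourhood isomorphic to a closed polydisc. Any two $k_v$-points of such a neighbourhood are linked.

\begin{lemma}\label{curve}
Let $Y$ be smooth and quasi-projective over $k$, let $k'/k$ be finite, and let $y_1\in Y(k)$ and $y_0\in Y(k')$. Let $\Sigma$ be a nonempty finite set of real or odd places of $k$. For each $v\in\Sigma$, let $v'$ be a place of $k'$ above $v$ with $k'_{v'}=k_v$. Suppose that $y_1$ is linked to the image $y_{0,v'}\in Y(k_v)$ of $y_0$.

Then there are a smooth affine geometrically connected curve $T$, a morphism $T\to Y$, a point $t_1\in T(k)$ above $y_1$, and a closed point $t_0$ with residue field $k'$ above $y_0$, such that
\[t_{0,v'}-t_1\in 2h_0(T_{k_v})\qquad\text{for all }v\in\Sigma .\]
\end{lemma}

\begin{proof}
By Jouanolou's lemma \cite{Jou}, some torsor under a vector bundle on $Y$ is affine. The points lift to this torsor. So do paths and discs, with prescribed values at $0$ and $1$. We may therefore assume that $Y$ is closed in $\A^N$.

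Choose a complement to the tangent bundle of $Y$ in the trivial bundle of rank $N$. The map $(y,n)\mapsto y+n$ from this complement to $\A^N$ is \'etale along the zero section. We obtain an \'etale morphism $\nu:U\to\A^N$, with $Y\subset U$, and a retraction $U\to Y$.

For $v\in\Sigma$ let $D_v$ be the closed unit disc if $v$ is odd, and the interval $[0,1]$ if $v$ is real. By weak approximation, choose a generator $\theta$ of $k'/k$ with the following properties for each $v\in\Sigma$. Its image $\theta_{v'}$ is a unit if $v$ is odd and lies in $(0,1)$ if $v$ is real, and its other conjugates lie outside $D_v$. After reparametrizing, the hypothesis gives a map $\gamma_v:D_v\to Y$, analytic or $C^\infty$, with $\gamma_v(0)=y_1$ and $\gamma_v(\theta_{v'})=y_{0,v'}$.

Let $\mu\in k[s]$ be the product of $s$ and the minimal polynomial of $\theta$. Choose $\gamma_0\in k[s]^N$ with $\gamma_0(0)=y_1$ and $\gamma_0(\theta)=y_0$. The maps $(\gamma_v-\gamma_0)/\mu$ are analytic or continuous on $D_v$. So one polynomial map $\delta\in k[s]^N$ approximates all of them uniformly. Put $\gamma=\gamma_0+\mu\delta$ and
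\[T'=\A^1\times_{\gamma,\A^N,\nu}U .\]
This curve is \'etale over $\A^1$ and maps to $Y$. It contains the points $t_1=(0,y_1)$ and $t_0=(\theta,y_0)$.

If the approximation is close enough, the implicit function theorem gives a unique section $\sigma_v:D_v\to T'$ close to $s\mapsto(s,\gamma_v(s))$. By uniqueness it passes through $t_1$ and $t_{0,v'}$. Hence the component $T$ of $T'$ containing $t_1$ also contains $t_0$. It is geometrically connected because it has a rational point.

Let $J$ be the generalized Jacobian of $T$, and consider the map $D_v\to J$ given by $s\mapsto\sigma_v(s)-t_1$. If $v$ is real, its image lies in the identity component of $J(\R)$, which is divisible. If $v$ is odd, pull back the covering $[2]:J\to J$ to $D_v$. Over a completed algebraic closure the result is obtained by extracting square roots of units on the disc, and such units are squares. So the covering is geometrically trivial. Its component through the rational point above $0$ given by the origin of $J$ is therefore a section defined over $k_v$. In both cases $t_{0,v'}-t_1\in2J(k_v)$.
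\end{proof}

\section{\textsc{Curves that split a quaternion algebra}}

\subsection{The parameter space}

For a ternary form $P$ of degree $8e$, let $\Gamma_P$ be the curve $P=0$. We define three kinds of $k$-schemes by their points in a $k$-algebra $R$.
\begin{itemize}
\item[$\bullet$] A point of $H$ is a pair $(P,E)$. Here $P$ is a form of degree $8e$ over $R$ such that the fibres of $\Gamma_P$ are geometrically integral and smooth at their points on $Z$. The second entry is a relative effective divisor $E$ of degree $8e^2$ on $Z_{R[i]}$ such that
\[E+\bar E=\dv(P|_Z).\]
The scheme $E$ lies in $Z\cap\Gamma_P$, so it is also a relative Cartier divisor on $\Gamma_{P,R[i]}$.
\item[$\bullet$] For $r\in\Z$, a point of $Y'_r$ is a point $(P,E)$ of $H$ together with $L\in\Pic^r_{\Gamma_P/R}(R[i])$ such that $\OO(E)\otimes L\otimes\bar L^{-1}=\OO(e)$.
\item[$\bullet$] For $r\ge64e^2$, a point of $Y_r$ is a quadruple $(P,E,\Delta,s)$. Here $(P,E)$ is a point of $H$, $\Delta$ is a relative effective Cartier divisor of degree $r$ on $\Gamma_{P,R[i]}$, and $s$ is an isomorphism $\OO(E+\Delta-\bar\Delta)\cong\OO(e)$.
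\end{itemize}
Over a field, we regard $s$ as a rational section of $\OO(e)$ with
\[\dv s=E+\Delta-\bar\Delta .\]
These data are an explicit form of twisted line bundles. Deforming such objects in order to control a Brauer class is an idea familiar from de Jong's work \cite{dJ}.

\begin{lemma}\label{smooth}
The schemes $H$, $Y'_r$ and $Y_r$ are smooth and quasi-projective over $k$. The morphism $Y'_r\to H$ is a torsor under the relative $\Pic^0$ of the curves $\Gamma_P$. There is a unit $c$ on $Y_r$ such that
\[s\bar s=c\,f\quad\text{on }\Gamma_P .\]
\end{lemma}

\begin{proof}
Representability and quasi-projectivity follow from the existence of Hilbert schemes, of Picard schemes of families of integral curves, and of Weil restrictions.

Over $\bar k$, an object over $R[i]$ is a pair of objects over $R$, indexed by $\pm$, and conjugation exchanges them. A point of $H_{\bar k}$ is then given, subject to an open condition, by three successive choices: a divisor $E_+$, a nonzero section of $\OO_Z(8e)(-E_+)$, and a lift of that section to a form $P$. The degree $8e^2$ of this line bundle exceeds $2g(Z)-2=2e(2e-3)$. So $H$ is smooth.

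The divisors $E+\bar E$ and $\dv f$ on $\Gamma_P$ agree on every fibre. As $H$ is reduced, they agree in the family. Hence the two conditions defining $(Y'_r)_{\bar k}$ are equivalent, and they determine $L_-$ from $L_+$. This proves the assertions on $Y'_r$.

We have $r>2p_a(\Gamma_P)-2$. So $Y_r\to Y'_r$ is, \'etale locally, a torsor under $\mathbb G_m^2$ over a product of two projective bundles, and $Y_r$ is smooth. Finally, $s\bar s$ and $f$ are sections of $\OO(2e)$ on $\Gamma_P$ with the same divisor. Their ratio is a unit on the base.
\end{proof}

From now on we put $Y=Y_r$, where $r=76e^2$ if $e$ is even and $r=76e^2+1$ if $e$ is odd.

\subsection{Explicit points}\label{explicit}

Let $F$ be a field containing $k$ and let $c\in F^\times$. Let $a$ and $b$ be ternary forms over $F[i]$, of degrees $4e$ and $3e$. Put
\[Q_c(a,b)=a\bar a-cf\,b\bar b .\]
This is a reduced norm from the quaternion algebra $(-1,cf)$. We call $(a,b,c)$ \emph{admissible} if the curve $\Gamma$ defined by $Q_c(a,b)$ is smooth. In that case set
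\[E=\{a=f=0\},\qquad\Delta=\{a=\bar b=0\}+8e\cdot(\Gamma\cap\{x_0=0\}),\qquad s=a/b .\]
The divisor $\Delta$ has degree $12e^2+64e^2=76e^2$. On $\Gamma$ we have
\[\dv a=E+\{a=b=0\}+\{a=\bar b=0\},\qquad\dv b=\{a=b=0\}+\{\bar a=b=0\}.\]
Therefore $\dv s=E+\Delta-\bar\Delta$ and $s\bar s=cf$.

\begin{itemize}
\item[$\bullet$] If $e$ is even, we obtain two points of $Y(F)$:
\[y^\pm(a,b,c)=(\pm Q_c(a,b),E,\Delta,s).\]
\item[$\bullet$] If $e$ is odd, let $x\in\Gamma(F)$, and let $z\in Z(F[i])$ satisfy $a(z)=0$. We obtain points of $Y(F)$:
\begin{align*}
y^-(a,b,c;x)&=(-Q_c(a,b),\ E,\ \Delta+x,\ s),\\
y^+(a,b,c;z)&=(Q_c(a,b),\ E-z+\bar z,\ \Delta+z,\ s).
\end{align*}
\end{itemize}
These formulas define morphisms from the reduced varieties of parameters to $Y$. To ensure that $x\in\Gamma(F)$, we shall fix homogeneous coordinates of $x$ and an element $\gamma\in F[i]$ with $\gamma\bar\gamma=cf(x)$, and impose the linear condition $a(x)=\gamma b(x)$.

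\begin{lemma}\label{bertini}
Fix $c\in F^\times$, $z\in Z(F[i])$, $x\in(\PP^2\setminus Z)(F)$ and $\gamma$ as above. The triple $(a,b,c)$ is admissible for general $(a,b)$ in each of the following linear spaces: all pairs; the pairs with $a(z)=0$; the pairs with $a(x)=\gamma b(x)$. For a general pair with $a(x)=b(x)=0$, the only singularity of $\Gamma$ is a node at $x$.
\end{lemma}

\begin{proof}
Geometrically, $Q=a_+a_--cf\,b_+b_-$ for four independent forms. At a point of the plane where no condition is imposed, their $1$-jets are arbitrary. The equations $Q=dQ=0$ have codimension $3$ in the space of jets. To see this on $Z$, note that where $a_+=a_-=0$ we have $dQ=-c\,b_+b_-\,df$ with $df\neq0$. So a general $\Gamma$ is smooth away from the imposed points.

At $z$ and $\bar z$, the same term $-c\,b_+b_-\,df$ shows that $dQ\ne0$ in general. This includes the case $z=\bar z$. In the third space, $dQ(x)\ne0$ in general, because $a(x)\ne0$ and the derivatives at $x$ are free. In the last space the Hessian at $x$ is $da_+da_--cf(x)\,db_+db_-$, which is nondegenerate in general.
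\end{proof}

\subsection{A local-global criterion}

\begin{proposition}\label{criterion}
Let $k'/k$ be finite, and let $y_1\in Y(k)$ and $y_0\in Y(k')$. Write $P_j$ and $c_j$ for the values of $P$ and $c$ at $y_j$. Let $\Sigma$ consist of all the real places of $k$ and finitely many odd places. For each $v\in\Sigma$ let $v'$ be a place of $k'$ above $v$ with $k'_{v'}=k_v$. Assume that:
\begin{itemize}
\item[(a)] $(-1,-c_1)$ is ramified exactly at $\Sigma$, and $(-1,-c_0)$ exactly at the places $v'$;
\item[(b)] $y_1$ and $y_{0,v'}$ are linked for each $v\in\Sigma$;
\item[(c)] $P_0$ is of the form $Q_{c_0}(a_0,b_0)$, and $P_1$ is of the form $-Q_{c_1}(a_1,b_1)$.
\end{itemize}
Then $f$ is a sum of six squares in $K$.
\end{proposition}

\begin{proof}
Let $T\to Y$, $t_0$ and $t_1$ be given by Lemma \ref{curve}. We apply Lemma \ref{salberger} to the unit $u=-c$ and the cycle $t_1-t_0$. By (a), the only local points of this cycle that are not good are $t_1$ and $t_{0,v'}$, for $v\in\Sigma$. Their difference lies in $2h_0(T_{k_v})$. Signs and even multiplicities are irrelevant modulo $Nh_0$, so the hypothesis of the lemma holds. We obtain a sum $\Theta$ of good points with
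\begin{equation}\label{equiv}
t_1-t_0-\Theta\in Nh_0(T).
\end{equation}

Consider the class
\[\Psi=(-1,cf,P)\in H^3(K(T),\Z/2).\]
It is unramified on the curve $T_K$. Indeed, $cf$ is a unit there. If $P$ vanishes at a closed point of $T_K$, the residue field of that point is the function field of the generic curve $\Gamma_P$ over $k(T)$. In that field $cf=s\bar s$ is a norm, so the residue of $\Psi$ vanishes.

For a closed point $t$ of $T$ put
\[\psi(t)=\cores_{k(t)/k}(-1,c(t)f,P_t)\in H^3(K,\Z/2),\]
and extend $\psi$ to zero-cycles by linearity. Let $\varphi\in k(T)^\times$ be equal to $1$ on $\partial T$. The class $(\varphi)\cup\Psi$ has zero residues on $\partial T$. So the reciprocity law on $T^c_K$ gives $\psi(\dv\varphi)=0$. Moreover, $\psi$ vanishes on points whose residue field contains $i$, and on multiples of $2$. Thus $\psi$ factors through $h_0(T)/Nh_0(T)$.

We evaluate $\psi$ on the three terms of \eqref{equiv}.
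\begin{itemize}
\item[$\bullet$] The form $P_0$ is a reduced norm from $(-1,c_0f)$. Hence $\psi(t_0)=0$.
\item[$\bullet$] The form $-P_1$ is a reduced norm from $(-1,c_1f)$. Hence $\psi(t_1)=(-1,c_1f,-1)$. By (a), $c_1$ is totally positive, so it is a sum of four squares and $(-1,-1,c_1)=0$. Therefore $\psi(t_1)=(-1,-1,f)$.
\item[$\bullet$] At a good point, $(-1,c(t)f)=(-1,-f)$. By the projection formula, $\psi(\Theta)=(-1,-f,\lambda)$, where $\lambda$ is the product of the $N_{k(t)/k}(P_t)$ over the points of $\Theta$.
\end{itemize}
So $(-1,-1,f)=(-1,-f,\lambda)$, and Lemma \ref{pfister} applies.
\end{proof}

\section{\textsc{Local study}}

\subsection{Real places}

In this subsection the ground field is $\R$ and $f$ is positive definite. We use two classical facts about a smooth projective geometrically connected real curve $C$ of genus $g$ (see \cite[\S\S2--3]{GH}).
\begin{itemize}
\item[(R1)] If $C(\R)=\emptyset$, there is $\varphi\in\C(C)$ with $\varphi\bar\varphi=-1$. It satisfies $\dv\varphi=\Delta-\bar\Delta$ with $\deg\Delta\equiv g-1\pmod2$.
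\item[(R2)] If $C(\R)$ is a single circle, the real points of the Jacobian of $C$ form a connected group.
\end{itemize}

Let $\mathcal S$ be the real manifold of pairs $(p,E)$, where $p$ is a nonzero real section of $\OO_Z(8e)$ and $E$ is an effective divisor on $Z_\C$ with $\dv p=E+\bar E$.

\begin{lemma}\label{parity}
One connected component $\mathcal S^\circ$ of $\mathcal S$ contains all the following points, where $a$ runs over the nonzero complex sections of $\OO_Z(4e)$:
\begin{itemize}
\item[(i)] $(-a\bar a,\dv a)$;
\item[(ii)] $(a\bar a,\dv a)$, if $e$ is even;
\item[(iii)] $(a\bar a,\dv a-z+\bar z)$ with $a(z)=0$, if $e$ is odd.
\end{itemize}
\end{lemma}

\begin{proof}
Let $d\ge0$. Consider the pairs $(\Delta,\sigma)$, where $\Delta$ is an effective divisor of degree $d$ on $Z_\C$, and $\sigma$ is a nonzero rational section of $\OO(4e)$ such that $E=\dv\sigma-\Delta+\bar\Delta$ is effective. By Riemann--Roch they form the complement of the zero section in a continuous complex vector bundle over $\mathrm{Sym}^dZ(\C)$. So the points $(\sigma\bar\sigma,E)$ form a connected subset $\mathcal S_d$ of $\mathcal S$.

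Adding a pair of conjugate points to $\Delta$ shows that $\mathcal S_d\subset\mathcal S_{d+2}$. It also shows that effectivity of $\Delta$ is no restriction. Let $\mathcal S^\circ$ be the component containing the $\mathcal S_d$ with $d\equiv e\pmod 2$.

For (ii) take $\sigma=a$ and $\Delta=0$. For (iii) take $\sigma=a$ and $\Delta=z$. For (i) take $\sigma=a\varphi$ with $\varphi$ as in (R1), and note that $g(Z)-1=e(2e-3)\equiv e\pmod 2$.
\end{proof}

Let $\mathcal H\subset H(\R)$ be the set of $(P,E)$ such that $P$ is positive definite, $\Gamma_P$ is smooth and $(P|_Z,E)\in\mathcal S^\circ$.

A real point of $Y'_n$, for any $n$, is represented by a Cartier divisor $\Delta$, not necessarily effective, and a section $s$ with $\dv s=E+\Delta-\bar\Delta$. The sign of $c=s\bar s/f$ does not depend on these choices and is locally constant.

\begin{lemma}\label{connected}
\begin{itemize}
\item[(i)] The space $\mathcal H$ is connected.
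\item[(ii)] Let $L\in Y'_n(\R)$ and $L'\in Y'_{n'}(\R)$ lie over $\mathcal H$, both with $c>0$. Then $n\equiv n'\pmod2$. If $n=n'$, they lie in the same component of $Y'_n(\R)$.
\item[(iii)] The map $Y(\R)\to Y'_r(\R)$ is bijective on connected components.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Consider first all pairs $(P,E)$ with $P$ positive definite and $(P|_Z,E)\in\mathcal S^\circ$. They form an open subset of an affine bundle over $\mathcal S^\circ$. Its fibres are convex. They are nonempty, since one may add a large multiple of $f^4$ to $P$. So these pairs form a connected manifold. It has the same dimension as the space of forms $P$ and maps to that space with finite fibres.

A singular positive definite form has two distinct conjugate singular points. Such forms therefore have real codimension at least $2$, and removing them leaves the manifold connected.

(ii) Over smooth curves, $Y'_n\to H$ is smooth and proper. So $Y'_n(\R)$ is a locally trivial fibration over $\mathcal H$. By (i), we may assume that $L$ and $L'$ lie over the same point $(P,E)$.

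Represent them by $(\Delta,s)$ and $(\Delta',s')$, rescaled so that $s\bar s=s'\bar s'$. By Hilbert's Theorem 90, $s'/s=\chi/\bar\chi$ for a function $\chi$. Then $\Delta'-\Delta-\dv\chi$ is invariant under conjugation. As $\Gamma_P$ has no real point, this divisor is $\Delta''+\bar\Delta''$ for some $\Delta''$. Hence $n'-n$ is even. If $n=n'$, the difference of $L'$ and $L$ lies in the image of the norm $\Pic^0(\C)\to\Pic^0(\R)$, which is connected.

(iii) The map is a surjective submersion. Each fibre is a $\C^\times$-bundle over a complex projective space, hence connected.
\end{proof}

\begin{proposition}\label{real}
Let $c_0,c_1>0$.
\begin{itemize}
\item[(i)] Let $e$ be even. There are nonempty open sets $\Omega_0$ and $\Omega_1$ of pairs $(a,b)$ such that $y^+(a_0,b_0,c_0)$ and $y^-(a_1,b_1,c_1)$ are defined and linked whenever $(a_j,b_j)\in\Omega_j$.
\item[(ii)] Let $e$ be odd. Let $z\in Z(\C)$ and $x\in\PP^2(\R)$, and let $\gamma\in\C$ satisfy $\gamma\bar\gamma=c_1f(x)$. There are nonempty open sets $\Omega_0\subset\{a(z)=0\}$ and $\Omega_1\subset\{a(x)=\gamma b(x)\}$ such that $y^+(a_0,b_0,c_0;z)$ and $y^-(a_1,b_1,c_1;x)$ are defined and linked whenever $(a_j,b_j)\in\Omega_j$.
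\end{itemize}
\end{proposition}

\begin{proof}
Put $q=x_0^2+x_1^2+x_2^2$. In both cases let $\Omega_0$ consist of the admissible pairs near $(f^2,0)$ in the relevant linear space. It is nonempty by Lemma \ref{bertini}. For these pairs $Q_{c_0}$ is positive definite. By Lemma \ref{parity}(ii) and (iii), the point $y^+$ lies over $\mathcal H$.

(i) Let $\Omega_1$ consist of the admissible pairs near $(0,q^{3e/2})$. For these, $-Q_{c_1}$ is positive definite, so $y^-$ lies over $\mathcal H$ by Lemma \ref{parity}(i). Lemma \ref{connected} concludes.

(ii) Now $b$ has odd degree, so it must have a real zero, and we pass through a nodal curve. Let $l_1,l_2$ be independent real linear forms vanishing at $x$. Take a general pair $(a_*,b_*)$ vanishing at $x$ and close to $(0,(l_1+il_2)q^{(3e-1)/2})$. The form $P_*=-Q_{c_1}(a_*,b_*)$ is positive on $\PP^2(\R)\setminus\{x\}$ and has a nondegenerate minimum at $x$. The curve $\Gamma_*$ that it defines has a single node, so it is geometrically integral. With $E_*=\dv(a_*|_Z)$, we get a point $h_*=(P_*,E_*)\in H(\R)$. By Lemma \ref{parity}(i), the nearby points $(P,E)$ with $P$ positive definite and $\Gamma_P$ smooth belong to $\mathcal H$. So $h_*$ lies in the closure of $\mathcal H$.

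We claim that $Y'_r$ has a real point over $h_*$. The normalization of $\Gamma_*$ has no real point, and on it the section $s=a_*/b_*$ satisfies $s\bar s=c_1f$. Hence $\dv s-E_*$ has the form $\Delta-\bar\Delta$. Let $x'$ and $\bar x'$ be the two points above $x$. Multiply $s$ by a suitable $\chi/\bar\chi$, so that it becomes regular at $x'$ with value $\rho=\sqrt{c_1f(x)}$. The equation $s\bar s=c_1f$ then gives $s(\bar x')=\rho$. Thus $s$ is a unit at the node of $\Gamma_*$, and $\Delta$ can be chosen in the smooth locus. This gives a real point of some $Y'_n$ over $h_*$, with $c>0$.

Since $Y'_n\to H$ is smooth, this point extends to a continuous section over a neighbourhood of $h_*$ in $H(\R)$. The neighbourhood meets $\mathcal H$. Comparing with $y^+$ by Lemma \ref{connected}(ii) gives $n\equiv r\pmod2$. After adding or subtracting pairs of conjugate points, we may assume that $n=r$, which proves the claim. By the same lemma, over a small connected neighbourhood $\mathcal U$ of $h_*$, the section takes its values in the component of $Y'_r(\R)$ containing the image of $y^+$.

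Let $\Omega_1$ consist of the admissible pairs in $\{a(x)=\gamma b(x)\}$ that are sufficiently near $(a_*,b_*)$. For such a pair, $y^-$ lies over a point of $\mathcal U$. The corresponding curve is smooth, and its real locus contains $x$. By the Morse lemma that locus is a single circle. By (R2), the fibre of $Y'_r(\R)$ containing the image of $y^-$ is connected. This fibre meets the section, so $y^-$ and $y^+$ are linked.
\end{proof}

\subsection{Finite places}

\begin{lemma}\label{junction}
Let $F$ be the completion of $k$ at an odd place, and let $\zeta\in F[i]$ satisfy $\zeta\bar\zeta=-1$. Let $(a,b,c)$ be admissible over $F$.
\begin{itemize}
\item[(i)] If $e$ is even, then $y^-(\zeta a,\zeta b,c)=y^+(a,b,c)$.
\item[(ii)] If $e$ is odd, $z\in Z(F)$ and $a(z)=0$, then $y^-(\zeta a,\zeta b,c;z)=y^+(a,b,c;z)$.
\end{itemize}
\end{lemma}

\begin{proof}
Multiplying $(a,b)$ by $\zeta$ changes the sign of $Q_c$ and leaves $E$, $\Delta$ and $s$ unchanged. In (ii) we also have $z=\bar z$.
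\end{proof}

Such a $\zeta$ always exists, since units are norms at an odd place. The next lemma is needed only for odd $e$.

\begin{lemma}\label{localpoint}
Let $F$ be a finite extension of $\Q_p$ and let $e$ be odd. There is a closed point $x$ of $\PP^2_F\setminus Z$, of odd degree, such that $-f(x)$ is a norm in $F(x)$.
\end{lemma}

\begin{proof}
We may assume that $i\notin F$. If $Z$ has a closed point of odd degree, then $f$ takes values in every square class of its residue field at nearby points, and we are done. Suppose that it has none.

Let $u\in F^\times$ be an element that is not a norm. By the theorem of Roquette and Lichtenbaum \cite{Lic}, the kernel of $\Br F\to\Br F(Z)$ has order equal to the index of $Z$. This index is even, so $(-1,u)$ splits over $F(Z)$. The symbol $(-1,u,f)$ is therefore unramified on $\A^2_F$. It comes from $H^3(F,\Z/2)=0$, so it vanishes. Hence $\langle1,1,-u,-u\rangle$ represents $f$ over $F(\PP^2)$.

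A representation defines a rational map $\PP^2\dashrightarrow\PP^3$. Resolve it by a sequence of blow-ups $\pi:X'\to\PP^2$. We obtain a line bundle $M$ on $X'$, four sections $g_1,\dots,g_4$ of $M$ with no common zero, and a rational section $\delta$ of $M\otimes\pi^*\OO(-e)$, such that
\[g_1^2+g_2^2-u(g_3^2+g_4^2)=\delta^2\,\pi^*f .\]
The left side does not vanish at any closed point of odd degree, because the quadratic form is anisotropic there. Neither does $\pi^*f$. So the support of $\dv\delta$ has no point of odd degree, and $\dv\delta$ has even intersection number with every divisor. It follows that $(M\cdot M)\equiv e^2\equiv1\pmod2$.

The locus $g_1=g_2=0$ supports a zero-cycle of degree $(M\cdot M)$, so it has a point of odd degree. The same holds for $g_3=g_4=0$. At these two points, $f$ is congruent modulo norms to $-u$ and to $1$ respectively. In the chosen quadratic form we may replace $-u$ by any element that is not a norm, provided the form remains anisotropic. It remains to compare with the class of $-1$, and we distinguish two cases.

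If $-1$ is a norm in $F$, then $-f$ is a norm at the second point. If $-1$ is not a norm, take $u=-1$; both points then give $f\equiv1$. In this case apply the whole argument to the form $-f$ in place of $f$. It defines the same curve $Z$, and the second point is one where $-f$ is a norm.
\end{proof}

\section{\textsc{Global study}}

We return to a number field $k$ and to a form $f$ as in Theorem \ref{intro}.

\subsection{Degrees divisible by four}

\begin{proposition}\label{even}
If $e$ is even, then $f$ is a sum of six squares in $K$.
\end{proposition}

\begin{proof}
Let $\Sigma$ consist of the real places of $k$, together with one odd place inert in $k(i)$ if their number is odd. Choose $c\in k^\times$ such that $(-1,-c)$ is ramified exactly at $\Sigma$. Then $c$ is totally positive.

We choose two pairs $(a_0,b_0)$ and $(a_1,b_1)$ over $k(i)$ by weak approximation. At each real place, take them in the open sets of Proposition \ref{real}(i). At the odd place of $\Sigma$, if there is one, fix an admissible triple $(a,b,c)$ over the completion, and take the two pairs close to $(a,b)$ and $(\zeta a,\zeta b)$.

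Put $y_0=y^+(a_0,b_0,c)$ and $y_1=y^-(a_1,b_1,c)$. These points are linked at the real places. At the odd place they are close to a common point by Lemma \ref{junction}(i), so they are linked there too. Proposition \ref{criterion} applies with $k'=k$.
\end{proof}

\subsection{The remaining degrees}

For odd $e$ we need a global point $x$ at which $cf$ is a norm, and which lies near $Z$ at the auxiliary odd place.

\begin{lemma}\label{point}
Let $e$ be odd. After replacing $k$ by an extension of odd degree, we can find:
\begin{itemize}
\item[$\bullet$] a set $V$ of at most one odd place, inert in $k(i)$;
\item[$\bullet$] a point $z_v\in Z(k_v)$ for $v\in V$;
\item[$\bullet$] an element $c\in k^\times$ such that $(-1,-c)$ is ramified exactly at $V$ and at the real places.
\end{itemize}
They have the following property. There is a closed point $x\notin Z$ of odd degree such that $cf(x)$ is a norm in $k(x)$. For $v\in V$, the scheme $x\otimes k_v$ consists of one rational point, which can be taken arbitrarily close to $z_v$, and of points whose residue fields contain $i$.
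\end{lemma}

\begin{proof}
Let $S$ be a finite set of finite places, containing the dyadic ones, outside which $f$ is integral and has smooth reduction. For $v\in S$ with $i\notin k_v$, Lemma \ref{localpoint} gives a point over an extension $F_v/k_v$ of odd degree. There is an extension of $k$ of odd degree whose completions above each such $v$ are $F_v$ and copies of $k_v(i)$. Replace $k$ by it. We may then assume that, for each $v\in S$, the value of $-f$ is a norm at some $k_v$-point of the plane.

By Hilbert's irreducibility theorem with weak approximation \cite{Eke}, there is a line $\ell$ over $k$ that passes near these local points and meets $Z$ in a single reduced closed point, with residue field $k_1$ not containing $i$. Choose an affine coordinate $t$ on $\ell$, and let $g(t)$ be the restriction of $f$. It has degree $2e$. Let $g_0$ be its leading coefficient and let $\theta\in k_1$ be a root.

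If the number of real places of $k$ is even, put $V=\emptyset$. Otherwise, by Chebotarev's theorem, let $V$ consist of one place $v\notin S$, inert in $k(i)$, such that $g$ has a root $z_v$ in $k_v$. Choose $c$ as in the statement.

Put $T=\A^1\setminus\{g=0\}$ and $u=cg$. At every place $v$ there is a good point $x_v$ of odd degree on $T_{k_v}$:
\begin{itemize}
\item[$\bullet$] at a real place, $cg$ is positive;
\item[$\bullet$] at a place of $S$, use the choice of $\ell$ and the fact that $-c$ is a norm;
\item[$\bullet$] at a place of $V$, the polynomial $g$ takes values in every square class arbitrarily near its simple root $z_v$;
\item[$\bullet$] at any other finite place, $-c$ is a norm, and the reduction of $f$ does not vanish identically on that of $\ell$. So $f$ is a unit at some unramified point of $\ell$ of odd degree.
\end{itemize}
For almost all $v$ we take $x_v$ to be one fixed rational point.

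Let $\pi_v$ be the monic polynomial defining $x_v$. The elements $h_v=\pi_v(\theta)$ form an id\`ele of $k_1$. Modulo norms from $k_v(i)$ we have
\[N_{k_1/k}(h_v)=g_0^{-\deg\pi_v}\,N_{k_v(x_v)/k_v}\bigl(g(x_v)\bigr)\equiv cg_0 .\]
By Hilbert reciprocity, this id\`ele is killed by the quadratic character of $k_1(i)/k_1$. So there is $h\in k_1^\times$ such that $h/h_v$ is a local norm for every $v$.

Choose a monic polynomial of odd degree over $k$ with value $h$ at $\theta$, and let $y$ be its divisor of zeros. The degree and the value at $\theta$ of the associated monic rational function identify $h_0(T_{k_v})$ with $\Z\oplus(k_1\otimes k_v)^\times$. Hence $y-x_v\in Nh_0(T_{k_v})$ for all $v$. Lemma \ref{salberger} gives a sum $\Theta$ of good points, of odd total degree. Take for $x$ a point of $\Theta$ of odd degree. At $v\in V$ it must contain the unique point of odd degree of $\Theta_{k_v}$, which is rational and close to $x_v$.
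\end{proof}

\begin{proposition}\label{odd}
If $e$ is odd, then $f$ is a sum of six squares in $K$.
\end{proposition}

\begin{proof}
Take $k$, $V$, $z_v$ and $c$ as in Lemma \ref{point}. For $v\in V$, use Lemma \ref{bertini} to choose an admissible triple $(a_v,b_v,c)$ over $k_v$ with $a_v(z_v)=0$. By Lemma \ref{junction}(ii),
\[y^-(\zeta a_v,\zeta b_v,c;z_v)=y^+(a_v,b_v,c;z_v).\]
Fix a neighbourhood $U_v\subset Y(k_v)$ of this point in which any two points are linked.

\smallskip
\emph{The point $x$.} Choose $x$ by Lemma \ref{point}, very close to $z_v$, and replace $k$ by $k(x)$. Replace $v\in V$ by the place given by the rational point of $x\otimes k_v$. The completion there is unchanged. The other places above it contain $i$. So $(-1,-c)$ is still ramified exactly at the set $\Sigma$ formed by $V$ and the real places.

Choose coordinates for $x$, close at $V$ to fixed coordinates for $z_v$. Choose $\gamma\in k(i)$ with $\gamma\bar\gamma=cf(x)$. At $v\in V$ the value $f(x)$ is small and $k_v(i)$ is a field, so $\gamma$ is small. Hence the linear space $\{a(x)=\gamma b(x)\}$ over $k_v$ contains pairs close to $(\zeta a_v,\zeta b_v)$. For these pairs, $y^-(a,b,c;x)\in U_v$.

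\smallskip
\emph{The point $z$.} The Weil restriction of $Z_{k(i)}$ to $k$ is smooth and geometrically integral. It has a point at each real place, and it has the point $z_v$ at $v\in V$. Choose a generically finite rational map from it to $\A^2$ that is \'etale at these local points. Apply Hilbert's irreducibility theorem with weak approximation to this map. We obtain a finite extension $k'/k$, a point $z\in Z(k'[i])$, and places $v'$ above the $v\in\Sigma$ with $k'_{v'}=k_v$. For $v\in V$, the point $z_{v'}$ is very close to $z_v$.

The set $\Sigma$ has even cardinality. So there is $c_0\in k'^\times$ such that $(-1,-c_0)$ is ramified exactly at the places $v'$. At each of them $c_0/c$ is a local norm. Multiplying $c_0$ by a global norm, we may assume that $c_0$ is very close to $c$ at each $v'$. For $v\in V$, the linear space $\{a(z)=0\}$ over $k'_{v'}$ then contains pairs close to $(a_v,b_v)$. For these pairs, $y^+(a,b,c_0;z)\in U_v$.

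\smallskip
\emph{Conclusion.} By weak approximation, choose $(a_1,b_1)$ over $k(i)$ with $a_1(x)=\gamma b_1(x)$, and $(a_0,b_0)$ over $k'(i)$ with $a_0(z)=0$. For $v\in V$ take them in the open sets just described. For real $v$ take them in the open sets of Proposition \ref{real}(ii). The points
\[y_1=y^-(a_1,b_1,c;x)\in Y(k),\qquad y_0=y^+(a_0,b_0,c_0;z)\in Y(k')\]
satisfy the hypotheses of Proposition \ref{criterion}. All our replacements of the ground field had odd degree, so Springer's theorem concludes.
\end{proof}

Propositions \ref{even} and \ref{odd} together give:

\begin{theorem}\label{main}
Let $k$ be a number field. Let $f$ be a ternary form of even degree over $k$ that is positive definite at every real place and defines a smooth curve. Then $f$ is a sum of six squares in $k(x_0,x_1,x_2)$.
\end{theorem}

\begin{corollary}
For $f$ as in Theorem \ref{main}, $-1$ is a sum of four squares in the function field of the threefold $u^2+w^2+f(1,x,y)=0$ over $k$.
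\end{corollary}

\begin{proof}
The Pfister form $8\langle1\rangle$ contains $\langle1,1,f\rangle$. So it is isotropic, hence hyperbolic, over that field. Its subform $5\langle1\rangle$ is then isotropic.
\end{proof}

\section{\textsc{Some remarks on the number of squares}}

\begin{example}\label{sharp}
Cassels \cite{Cas} proved the following for a real field $F$ and $d\in F$: if $X^2+d$ is a sum of $n+1$ squares in $F(X)$, then $d$ is a sum of $n$ squares in $F$. Since $7$ is not a sum of three squares in $\Q$, the polynomial $X^2+Y^2+7$ is not a sum of five squares in $\Q(X,Y)$.

For odd $e$, the extension given by $X=x^e$ and $Y=y^e$ has odd degree. By Springer's theorem, the smooth positive definite form
\[7x_0^{2e}+x_1^{2e}+x_2^{2e}\]
is not a sum of five squares of rational functions over $\Q$. This proves Theorem \ref{intro}(ii).
\end{example}

\begin{remark}
The proof never asks for a rational point on a given Jacobian. The zero-cycle $t_1-t_0$ on the auxiliary curve $T$ is global from the outset, and it is only moved within its class modulo norms. This is why no hypothesis on Tate--Shafarevich groups is needed.
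\end{remark}

\noindent\textbf{Question:} Is there a smooth positive definite ternary form over $\Q$, of degree divisible by $4$, that is not a sum of five squares?

\begin{thebibliography}{EKM08}
\footnotesize

\bibitem[Ben25]{Ben} O. Benoist. The Pythagoras number of fields of transcendence degree 1 over $\Q$. Preprint, 2025.

\bibitem[Cas64]{Cas} J. W. S. Cassels. On the representation of rational functions as sums of squares. \emph{Acta Arith.}, 9:79--82, 1964.

\bibitem[CT00]{CT} J.-L. Colliot-Th\'el\`ene. Principe local-global pour les z\'ero-cycles sur les surfaces r\'egl\'ees. \emph{J. Amer. Math. Soc.}, 13:101--124, 2000.

\bibitem[CTJ91]{CTJ} J.-L. Colliot-Th\'el\`ene and U. Jannsen. Sommes de carr\'es dans les corps de fonctions. \emph{C. R. Acad. Sci. Paris S\'er. I}, 312:759--762, 1991.

\bibitem[dJ04]{dJ} A. J. de Jong. The period-index problem for the Brauer group of an algebraic surface. \emph{Duke Math. J.}, 123:71--94, 2004.

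\bibitem[Eke90]{Eke} T. Ekedahl. An effective version of Hilbert's irreducibility theorem. In \emph{S\'eminaire de Th\'eorie des Nombres, Paris 1988--1989}, Progr. Math. 91. Birkh\"auser, 1990.

\bibitem[EKM08]{EKM} R. Elman, N. Karpenko and A. Merkurjev. \emph{The algebraic and geometric theory of quadratic forms}. Amer. Math. Soc. Colloq. Publ. 56, 2008.

\bibitem[GH81]{GH} B. H. Gross and J. Harris. Real algebraic curves. \emph{Ann. Sci. \'Ecole Norm. Sup.}, 14:157--182, 1981.

\bibitem[Izq15]{Izq} D. Izquierdo. Vari\'et\'es ab\'eliennes sur les corps de fonctions de courbes sur des corps locaux sup\'erieurs. arXiv:1509.07817, 2015.

\bibitem[Jan16]{Jan} U. Jannsen. Hasse principles for higher-dimensional fields. \emph{Ann. of Math.}, 183:1--71, 2016.

\bibitem[Jou73]{Jou} J.-P. Jouanolou. Une suite exacte de Mayer--Vietoris en $K$-th\'eorie alg\'ebrique. In \emph{Algebraic $K$-theory I}, Lecture Notes in Math. 341. Springer, 1973.

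\bibitem[Kat86]{Kat} K. Kato. A Hasse principle for two dimensional global fields. With an appendix by J.-L. Colliot-Th\'el\`ene. \emph{J. reine angew. Math.}, 366:142--183, 1986.

\bibitem[Lic69]{Lic} S. Lichtenbaum. Duality theorems for curves over $p$-adic fields. \emph{Invent. Math.}, 7:120--136, 1969.

\bibitem[Pou71]{Pou} Y. Pourchet. Sur la repr\'esentation en somme de carr\'es des polyn\^omes \`a une ind\'etermin\'ee sur un corps de nombres alg\'ebriques. \emph{Acta Arith.}, 19:89--104, 1971.

\bibitem[Ros96]{Ros} M. Rost. Chow groups with coefficients. \emph{Doc. Math.}, 1:319--393, 1996.

\bibitem[Sal88]{Sal} P. Salberger. Zero-cycles on rational surfaces over number fields. \emph{Invent. Math.}, 91:505--524, 1988.

\end{thebibliography}
\end{document}
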